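\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[hmargin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Fi}{\mathcal{I}}
\newcommand{\detC}{\det\nolimits_{\CC}}
\DeclareMathOperator{\vol}{vol}

\title{Extremal Projections of Complex $\ell_q$-Balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The orthogonal projection of the complex cross-polytope onto a complex subspace of codimension $k$ is shown to have at least $2^{-k}$ times the volume of a coordinate projection, and all cases of equality are determined. For $k=1$, this is the dual of the polydisc slicing theorem of Oleszkiewicz and Pe{\l}czy\'nski. More generally, $(q/2)^k$ is identified as the best dimension-free constant for projections of complex $\ell_q$-balls. It is a lower bound if $1\le q\le 2$ and an upper bound if $2\le q<\infty$. An exact formula for projections onto complex hyperplanes is also obtained.
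\end{abstract}

\maketitle

\section{Introduction}

For $1\le q<\infty$, let $B_q^n=\{x\in\CC^n:\sum_j|x_j|^q\le1\}$ be the unit ball of the complex space $\ell_q^n$. If $E\subseteq\CC^n$ is a complex subspace of dimension $m\geq1$ and $P_E$ is the orthogonal projection onto $E$, then the ratio
\begin{align}\label{eq:ratio}
 \rho_q(E)=\frac{\vol_{2m}(P_EB_q^n)}{\vol_{2m}(B_q^m)}
\end{align}
compares the shadow of $B_q^n$ on $E$ with its shadow on a coordinate subspace. Finding the extreme values of such ratios, and of their counterparts for sections, is a classical problem in convex geometry (see \cite{NT} for a survey).

For sections, Ball~\cite{Ball86,Ball89} proved that a central section of codimension $k$ of the real unit cube has volume at most $2^{k/2}$. The complex version for hyperplanes is due to Oleszkiewicz and Pe{\l}czy\'nski. Here, $B_\infty^n$ denotes the polydisc.

\begin{theorem}[\cite{OP}]\label{thm:OP}
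If $E\subseteq\CC^n$ is a complex hyperplane through the origin, then
\[
 \vol_{2n-2}(B_\infty^n\cap E)\le 2\vol_{2n-2}(B_\infty^{n-1}).
\]
\end{theorem}

\noindent Extremal hyperplane sections of complex $\ell_p$-balls, $0<p\le2$, were later found by Koldobsky and Zymonopoulou~\cite{KZ}.

For projections onto real hyperplanes, Cauchy's formula turns the problem into a Khinchin-type inequality. In this way, Szarek's inequality~\cite{Szarek} gives the sharp lower bound $2^{-1/2}$ for the real cross-polytope. Barthe and Naor~\cite{BN} extended this approach to real $\ell_q$-balls, and Eskenazis, Nayar and Tkocz~\cite{ENT} found the minimal hyperplane projections for $q$ close to $1$. In codimension $k$, the lower bound $2^{-k/2}$ for the real cross-polytope follows from Ball's theorem and the symmetric Mahler inequality, a proof of which was recently announced in~\cite{OpenAI}.

Neither route solves the complex problem. A complex hyperplane has real codimension two, so Cauchy's formula does not apply. Mahler's inequality is not sharp for the polydisc, and together with Theorem~\ref{thm:OP} it gives only $\rho_1(E)\ge\frac12(8/\pi^2)^{n-1}$. The best dimension-free estimate we are aware of is
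\[
 \rho_1(E)\ge (m/n)^m\geq e^{-k},\qquad k=n-m,
\]
which follows from Barthe's reverse Brascamp--Lieb inequality~\cite{Barthe}. To our knowledge, the optimal constant has been unknown even for $k=1$.

\medskip

Our first main result determines this constant in every codimension.

\begin{MainTheorem}\label{mthm:cross}
Let $E\subseteq\CC^n$ be a complex subspace of codimension $k$, $0\le k<n$. Then
\[
 \rho_1(E)\ge 2^{-k}.
\]
Equality holds if and only if there are $2k$ distinct indices $j_1,l_1,\dots,j_k,l_k$ and complex numbers $\lambda_1,\dots,\lambda_k$ of modulus one such that
\begin{align}\label{eq:extremal}
 E=\{x\in\CC^n: x_{l_r}=\lambda_rx_{j_r},\ r=1,\dots,k\}.
\end{align}
\end{MainTheorem}

\noindent In particular, this identifies all minimal projections of $B_1^n$ of codimension $k\le n/2$. After a linear change of variables, the inequality states that any $u_1,\dots,u_n$ spanning $\CC^m$ satisfy
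\[
 \vol_{2m}\Big\{\sum_j z_ju_j: z\in B_1^n\Big\}\ge 2^{m-n}\,\frac{(2\pi)^m}{(2m)!}\,\detC\Big(\sum_j u_ju_j^*\Big).
\]

Our second result gives the corresponding constant for every finite $q$.

\begin{MainTheorem}\label{mthm:lq}
Let $E\subseteq\CC^n$ be a complex subspace of codimension $k$, $1\le k<n$. Then
\[
 \rho_q(E)\ge\Big(\frac q2\Big)^k\quad\text{if }1\le q\le2,\qquad
 \rho_q(E)\le\Big(\frac q2\Big)^k\quad\text{if }2\le q<\infty.
\]
For all $q$ and $k$, this is the best constant independent of $n$. The inequalities are strict if $q\notin\{1,2\}$.
\end{MainTheorem}

\noindent We do not determine the extremal subspaces for fixed $n$ when $q\notin\{1,2\}$, or when $q=1$ and $k>n/2$.

\medskip

For hyperplanes, the deficit in Theorem~\ref{mthm:lq} can be computed exactly. We write $t_+=\max\{t,0\}$. Let $\theta_1,\dots,\theta_n$, $\Gamma_1,\dots,\Gamma_n$ and $\mathcal E$ be independent random variables, where $\theta_j$ is uniform on the unit circle, $\Gamma_j$ has density $t^{2/q-1}e^{-t}/\Gamma(2/q)$ on $(0,\infty)$, and $\mathcal E$ is standard exponential.

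\begin{MainTheorem}\label{mthm:hyper}
Let $n\geq2$, $1\le q<\infty$ and $E=\{x\in\CC^n:\sum_ja_jx_j=0\}$, where $\sum_j|a_j|^2=1$. Then
\[
 \rho_q(E)=\frac q2+\Big(1-\frac q2\Big)\sum_{j=1}^n
 \EE\bigg(|a_j|^2-\Big|\sum_{l\ne j}a_l\theta_l\,(\Gamma_l/\mathcal E)^{1-1/q}\Big|^2\bigg)_+ .
\]
\end{MainTheorem}

All three theorems come from a comparison for products of rotation invariant log-concave densities. We work with the following class.

\begin{definition}\label{def:adm}
An \emph{admissible potential} is a convex function $\psi(z)=u(|z|^2)$ on $\CC$, where $u\in C^\infty[0,\infty)$ and $u'>0$, such that all derivatives of $\psi$ have at most polynomial growth and $\int_\CC e^{-\psi}=1$. We call $u$ its \emph{profile} and $\Fi(\psi)=\int_\CC|\nabla\psi|^2e^{-\psi}$ its \emph{Fisher information}.
\end{definition}

\noindent Given admissible potentials $\psi_1,\dots,\psi_n$, we put $\Psi(x)=\sum_j\psi_j(x_j)$ and define the \emph{shadow integral}
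\[
 \Pi_E(\Psi)=\int_E\ \max_{\eta\in E^\perp}e^{-\Psi(x+\eta)}\,dx .
\]
Let $L_j:E^\perp\to\CC$ denote the restriction of the $j$-th coordinate.

\begin{MainTheorem}\label{mthm:func}
Let $E\subseteq\CC^n$ be a complex subspace of codimension $k$, $1\le k<n$. If $\psi_1,\dots,\psi_n$ are admissible potentials with concave profiles, then
\[
 \Pi_E(\Psi)\ge\detC\Big(\frac1{4\pi}\sum_{j=1}^n\Fi(\psi_j)\,L_j^*L_j\Big).
\]
If all profiles are convex, the reverse inequality holds.
\end{MainTheorem}

To prove Theorem~\ref{mthm:func}, we express the shadow integral through a product of $n$ functions with values in an exterior algebra, one for each coordinate. As in Lindeberg's proof of the central limit theorem, these factors are replaced one at a time. A planar identity, Proposition~\ref{prop:planar}, shows that each replacement changes the integral in the same direction. The final product is evaluated by the dimensional reduction of Parisi and Sourlas~\cite{PS} (see also \cite{BIS}). We prove the version needed here.

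\section{Shadow Integrals and Forms}\label{sec:forms}

The aim of this section is a formula for $\Pi_E(\Psi)$ in which each coordinate contributes one factor.

We identify $\CC^n$ with $\RR^{2n}$ and write $\langle\cdot,\cdot\rangle$ for the real inner product. The symbol $\det$ denotes the real determinant, so $\det T=|\detC T|^2$ for complex linear $T$. Throughout, $W=E^\perp$ has complex dimension $k$, and
\[
 \gamma_\varepsilon(s)=(2\pi\varepsilon)^{-k}e^{-|s|^2/(2\varepsilon)},\qquad s\in W,\ \varepsilon>0 .
\]
Note that $\sum_jL_j^*x_j=P_Wx$ for $x\in\CC^n$, and that $\sum_jL_j^*L_j=\Id$ on $W$.

Let $\xi_1,\dots,\xi_n$ be independent with densities $e^{-\psi_1},\dots,e^{-\psi_n}$, and set
\[
 V_j=\nabla\psi_j(\xi_j),\quad H_j=\nabla^2\psi_j(\xi_j),\quad
 S=\sum_jL_j^*V_j,\quad M=\sum_jL_j^*H_jL_j .
\]
Log-concave densities decay exponentially, so these variables have moments of all orders.

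\begin{lemma}\label{lem:area}
$\displaystyle\Pi_E(\Psi)=\lim_{\varepsilon\to0^+}\EE\big[\gamma_\varepsilon(S)\det(\varepsilon\Id+M)\big]$.
\end{lemma}

\begin{proof}
For $x\in E$, put $g_x(\eta)=\Psi(x+\eta)$, $\eta\in W$. The expectation equals
\[
 \int_E\int_We^{-g_x(\eta)}\,\gamma_\varepsilon(\nabla g_x(\eta))\det\big(\varepsilon\Id+\nabla^2g_x(\eta)\big)\,d\eta\,dx .
\]
The map $\eta\mapsto y=\sqrt\varepsilon\,\eta+\nabla g_x(\eta)/\sqrt\varepsilon$ is the gradient of a smooth, strongly convex function. It is therefore a diffeomorphism of $W$, with Jacobian $\varepsilon^{-k}\det(\varepsilon\Id+\nabla^2g_x)$. Moreover, $\eta$ minimizes $\zeta\mapsto g_x(\zeta)+\frac12|y-\sqrt\varepsilon\,\zeta|^2$, and the minimum is $g_x(\eta)+|\nabla g_x(\eta)|^2/(2\varepsilon)$. Hence the expectation is
\[
 (2\pi)^{-k}\int_E\int_W\max_{\zeta\in W}\exp\Big(-g_x(\zeta)-\tfrac12|y-\sqrt\varepsilon\,\zeta|^2\Big)\,dy\,dx .
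\]
As $g_x$ is coercive, the integrand tends to $e^{-|y|^2/2}\max e^{-g_x}$. Choose $b,C>0$ with $g_x(\zeta)\ge b|x|+b|\zeta|-C$ for all $x$ and $\zeta$. For $\varepsilon\le1$,
\[
 \tfrac12|y-\sqrt\varepsilon\,\zeta|^2\ge b|y|-b|\zeta|-\tfrac12b^2 .
\]
The integrand is thus bounded by a constant multiple of $e^{-b|x|-b|y|}$, and dominated convergence applies.
\end{proof}

We now factorize the determinant. For a Euclidean space $U$ of real dimension $r$, let $\mathcal A(U)$ be the complexified exterior algebra of $U\oplus U$. It is generated by anticommuting elements $\alpha(v),\beta(v)$ that depend linearly on $v\in U$. Given an orthonormal basis $(e_a)$, we write $\alpha_a=\alpha(e_a)$ and $\beta_a=\beta(e_a)$, and we let $[Z]$ be the coefficient of $\alpha_1\beta_1\cdots\alpha_r\beta_r$ in $Z$. For a symmetric matrix $T$, put $\omega_T=\sum_{a,b}T_{ab}\alpha_a\beta_b$. These definitions do not depend on the basis, and
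\begin{align}\label{eq:det}
 [e^{\omega_T}]=\det T,\qquad
 \big[\alpha(v_1)\beta(v_1)\cdots\alpha(v_r)\beta(v_r)\big]=\det(v_1,\dots,v_r)^2 .
\end{align}

By a \emph{form} on $U$ we mean a smooth map $t\mapsto Z(t)\in\mathcal A(U)$, $t\in U$, all of whose derivatives have at most polynomial growth. Let $\iota_a$ be the contraction with $\iota_a\alpha_b=\delta_{ab}$ and $\iota_a\beta_b=0$, and define
\[
 Q=\sum_a\Big(\beta_a\frac{\partial}{\partial t_a}+t_a\iota_a\Big).
\]
This is an odd derivation: $Q(ZZ')=(QZ)Z'+(-1)^{\deg Z}Z\,QZ'$ for homogeneous $Z$. For scalar functions $f$, vectors $v$ and constant $T$,
\[
 Qf=\beta(\nabla f),\qquad Q\alpha(v)=\langle t,v\rangle,\qquad Q\beta(v)=0,\qquad Q\omega_T=\beta(Tt).
\]
We call $Z$ \emph{closed} if $QZ=0$. (The operator $Q^2$ does not vanish, which plays no role below.) The basic closed form is
\[
 N=\tfrac12|t|^2-\omega_{\Id}.
\]

A linear map $L:U\to U'$ induces a pullback $L^\sharp$ of forms, which evaluates at $Lt$ and replaces $\alpha(v),\beta(v)$ by $\alpha(L^*v),\beta(L^*v)$. It is an algebra homomorphism with $L^\sharp\omega_T=\omega_{L^*TL}$. Checking on functions and generators shows that it commutes with $Q$.

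Let $\mathcal P\subseteq\mathcal A(U)$ be the convex cone generated by $1$ and all products of elements $\alpha(v)\beta(v)$, $v\in U$. It contains $e^{\omega_T}$ whenever $T$ is real and positive semidefinite. A form is called \emph{positive} if
\[
 Z(t)=\int e^{i\langle t,s(\sigma)\rangle}P(\sigma)\,d\nu(\sigma)
\]
for some positive measure $\nu$, a measurable map $s$ into $U$, and an integrable map $P$ into $\mathcal P$. Sums, products and pullbacks of positive forms are positive.

Finally, for continuous $Z:W\to\mathcal A(W)$ of at most polynomial growth, we set
\[
 \langle Z\rangle_\varepsilon=(2\pi)^{-2k}\int_W\big[e^{-\varepsilon N}Z\big]\,dt .
\]
For $s\in W$ and constant $P\in\mathcal A(W)$, Gaussian integration gives
\begin{align}\label{eq:wave}
 \big\langle e^{i\langle t,s\rangle}P\big\rangle_\varepsilon=\gamma_\varepsilon(s)\,\big[e^{\varepsilon\omega_\Id}P\big].
\end{align}

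\begin{lemma}\label{lem:rules}
Every form $Z$ on $W$ satisfies $\langle QZ\rangle_\varepsilon=0$. If $Z$ is positive, then $\langle Z\rangle_\varepsilon\ge0$.
\end{lemma}

\begin{proof}
As $N$ is even and closed, $e^{-\varepsilon N}QZ=QZ'$, where $Z'=e^{-\varepsilon N}Z$ is rapidly decreasing together with its derivatives. A contraction has no component of top degree. Thus $[QZ']=\sum_a\partial_a[\beta_aZ']$, which has integral zero. The second claim follows from \eqref{eq:wave} and \eqref{eq:det}.
\end{proof}

For $\phi\in C^2[0,\infty)$, we define $\phi(N)$ on $\CC=\RR^2$ by its terminating Taylor expansion. Writing $\tau$ for the variable in $\RR^2$ and $\Omega=\alpha_1\beta_1\alpha_2\beta_2=\frac12\omega_\Id^2$, this reads
\begin{align}\label{eq:taylor}
 \phi(N)=\phi\big(\tfrac12|\tau|^2\big)-\phi'\big(\tfrac12|\tau|^2\big)\,\omega_\Id+\phi''\big(\tfrac12|\tau|^2\big)\,\Omega .
\end{align}
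Let $\mathcal C$ be the space of all $\phi\in C^2[0,\infty)$ with $\phi''(x)\to0$ as $x\to\infty$, normed by $|\phi(0)|+|\phi'(0)|+\sup|\phi''|$. The next lemma is the dimensional reduction mentioned in the introduction. It relies on $W$ being a complex subspace.

\begin{lemma}\label{lem:reduction}
If $\phi_1,\dots,\phi_n\in\mathcal C$ satisfy $\phi_j(0)=1$, then
\[
 \Big\langle\prod_jL_j^\sharp\phi_j(N)\Big\rangle_\varepsilon
 =(2\pi)^{-k}\detC\Big(\varepsilon\Id-\sum_j\phi_j'(0)L_j^*L_j\Big).
\]
\end{lemma}

\begin{proof}
Put $T(s)=\varepsilon\Id+\sum_js_jL_j^*L_j$. Since each $L_j^*L_j$ has complex rank at most one, we can write $\detC T(s)=\sum_Jb_J\prod_{j\in J}s_j$, where $J$ runs over the subsets of $\{1,\dots,n\}$. It suffices to show that
\begin{align}\label{eq:multi}
 \Big\langle\prod_jL_j^\sharp\phi_j(N)\Big\rangle_\varepsilon
 =(2\pi)^{-k}\sum_Jb_J\prod_{j\in J}\big(-\phi_j'(0)\big)\prod_{j\notin J}\phi_j(0)
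\end{align}
for arbitrary $\phi_j\in\mathcal C$. If $\phi_j(x)=e^{-s_jx}$ with $s_j\ge0$, then by \eqref{eq:det} the left-hand side is
\[
 (2\pi)^{-2k}\det T(s)\int_We^{-\langle T(s)t,t\rangle/2}\,dt
 =(2\pi)^{-k}\sqrt{\det T(s)}=(2\pi)^{-k}\detC T(s),
\]
as required.

Both sides of \eqref{eq:multi} are multilinear and continuous on $\mathcal C^n$, the left one because of the Gaussian factor. It remains to see that the exponentials span a dense subspace of $\mathcal C$. Every continuous linear functional on $\mathcal C$ has the form $a\phi(0)+b\phi'(0)+\int\phi''\,d\nu$ with a finite signed measure $\nu$ on $[0,\infty)$. If it annihilates all exponentials, then
\[
 a-bs+s^2\int e^{-sx}\,d\nu(x)=0,\qquad s\ge0 .
\]
Letting $s\to0$ gives $a=b=0$, and then $\nu=0$ by the uniqueness of Laplace transforms.
\end{proof}

\section{Proof of Theorem~\ref{mthm:func}}

\subsection{A planar identity}
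Fix an admissible potential $\psi$ with profile $u$. Let $\xi$ have density $e^{-\psi}$, and put $V=\nabla\psi(\xi)$ and $H=\nabla^2\psi(\xi)$. Then $V=2u'(|\xi|^2)\,\xi$ is almost surely non-zero, and
\begin{align}\label{eq:hess}
 H=2u'(|\xi|^2)\,\Id-\kappa\,\frac{V\otimes V}{|V|^2},\qquad \kappa=-4|\xi|^2u''(|\xi|^2).
\end{align}
For $v\in\CC$, define
\begin{align}\label{eq:hdw}
\begin{gathered}
 h(v)=\frac1{2\pi}\,\mathbb P(|V|>|v|),\qquad d(v)=\frac1{4\pi}\,\EE\big(|V|^2-|v|^2\big)_+,\\
 w(v)=\frac1{4\pi}\,\EE\Big[\kappa\Big(1-\frac{|v|^2}{|V|^2}\Big)_+\Big].
\end{gathered}
\end{align}
These functions are bounded and rapidly decreasing, and $d$ and $w$ are continuous. We have $w\ge0$ if $u$ is concave, and $w\le0$ if $u$ is convex.

We use the Fourier transform $\hat f(\tau)=\int f(v)e^{i\langle\tau,v\rangle}dv$ and the Bessel functions $J_p$. Put $\phi(x)=\EE J_0(|V|\sqrt{2x})$. This function is smooth, belongs to $\mathcal C$, and satisfies
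\begin{align}\label{eq:phi0}
 \phi(0)=1,\qquad \phi'(0)=-\tfrac12\Fi(\psi).
\end{align}
For $r>0$ and $z=r|\tau|$, the functions $\frac1{2\pi}\mathbf 1_{\{|v|<r\}}$ and $\frac1{4\pi}(r^2-|v|^2)_+$ have Fourier transforms $r^2J_1(z)/z$ and $r^4J_2(z)/z^2$, respectively. Together with $(z^{-p}J_p)'=-z^{-p}J_{p+1}$, this yields, at $x=|\tau|^2/2$,
\begin{align}\label{eq:fourier}
 \phi(x)=\EE e^{i\langle\tau,V\rangle},\qquad -\phi'(x)=\hat h(\tau),\qquad \phi''(x)=\hat d(\tau),
\end{align}
as well as
\begin{align}\label{eq:what}
 |\tau|^2\,\hat w(\tau)=\EE\big[\kappa\,J_2(|V||\tau|)\big].
\end{align}

We associate with $\psi$ two forms on $\RR^2$:
\begin{align}\label{eq:GF}
 G=\EE\exp\big(i\langle\tau,V\rangle+\omega_H\big),\qquad
 F=\phi(N)=\EE e^{i\langle\tau,V\rangle}+\hat h\,\omega_\Id+\hat d\,\Omega .
\end{align}

\begin{lemma}\label{lem:closed}
The forms $G$ and $F$ are even, positive and closed.
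\end{lemma}

\begin{proof}
Both forms are even. They are positive because $H$ is positive semidefinite and $h,d\ge0$. Moreover, $QF=\phi'(N)\,QN=0$.

Write $G=\int_\CC\Xi\,dz$ with $\Xi=\exp\big(-\psi(z)+i\langle\tau,\nabla\psi(z)\rangle+\omega_{\nabla^2\psi(z)}\big)$. The symmetry of third derivatives gives $\sum_{a,b,c}\psi_{abc}\,\beta_c\alpha_a\beta_b=0$. Hence, in real coordinates $z_1,z_2$,
\[
 \sum_c\beta_c\frac{\partial\Xi}{\partial z_c}
 =\big(-\beta(\nabla\psi)+i\beta(\nabla^2\psi\,\tau)\big)\,\Xi=i\,Q\Xi .
\]
Integrating over $z$ shows that $QG=0$.
\end{proof}

\noindent The degree one part of $QG=0$ is Fathi's observation~\cite{Fathi} that the Hessian of $\psi$ provides a Stein kernel for the law of $V$. We can now compare the two forms.

\begin{proposition}\label{prop:planar}
There is a form $Y$ on $\RR^2$ such that $G-F=QY+\hat w\,\Omega$.
\end{proposition}

\begin{proof}
The scalar parts of $G$ and $F$ agree. Thus $G-F=\omega_D+g\,\Omega$, where $g$ is a scalar function and
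\[
 D(\tau)=\EE\big[He^{i\langle\tau,V\rangle}\big]-\hat h(\tau)\,\Id
\]
is a symmetric matrix. We determine $D$ and $g$ from $Q(G-F)=0$. By continuity, we may assume that $\tau\neq0$.

The degree one part of this equation is $D\tau=0$. Hence $D=\lambda\,\tau^\perp\otimes\tau^\perp$ for a scalar function $\lambda$, where $\tau^\perp=(-\tau_2,\tau_1)$. Put $e=\tau/|\tau|$ and $e'=\tau^\perp/|\tau|$. The angle $\vartheta$ from $e$ to $V$ is uniformly distributed and independent of $(\kappa,|V|)$. By \eqref{eq:hess},
\[
 \lambda|\tau|^2=D(e',e')-D(e,e)
 =\EE\big[\kappa\cos(2\vartheta)\,e^{i|V||\tau|\cos\vartheta}\big]
 =-\EE\big[\kappa\,J_2(|V||\tau|)\big].
\]
So $\lambda=-\hat w$ by \eqref{eq:what}, that is,
\[
 \omega_D=-\hat w\,AB,\qquad A=\tau_1\alpha_2-\tau_2\alpha_1,\quad B=\tau_1\beta_2-\tau_2\beta_1 .
\]

Put $f=\tau_1\partial_1\hat w+\tau_2\partial_2\hat w+2\hat w$. The definition of $Q$ gives
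\[
 Q(\alpha_1\alpha_2)=A,\qquad QA=\beta_1\alpha_2-\beta_2\alpha_1,\qquad Q(\hat wB)=f\beta_1\beta_2 .
\]
As $(QA)B=-A\beta_1\beta_2$ and $\Omega=-\alpha_1\alpha_2\beta_1\beta_2$, it follows that
\[
 Q(\hat wAB)=-(\hat w+f)\,A\beta_1\beta_2,\qquad Q(g\,\Omega)=-g\,A\beta_1\beta_2 .
\]
Therefore $Q(G-F)=0$ forces $g=\hat w+f$. Finally, $Y=-\alpha_1\alpha_2\,\hat wB$ satisfies
\[
 QY=-\hat wAB+f\,\Omega=G-F-\hat w\,\Omega. \qedhere
\]
\end{proof}

\subsection{Replacing the coordinates}
We return to $n$ potentials. Let $w_j$ and $d_j$ be the functions \eqref{eq:hdw} belonging to $\psi_j$, and abbreviate
\[
 \mathcal D=\detC\Big(\frac1{4\pi}\sum_j\Fi(\psi_j)L_j^*L_j\Big).
\]
For $J\subseteq\{1,\dots,n\}$ with $|J|=k$, put $\Delta_J=\detC\big(\sum_{l\in J}L_l^*L_l\big)$. Then $\Delta_J>0$ if and only if the coordinates $x_l$, $l\notin J$, form a basis of the dual of $E$. In this case, let $X^J$ be the random point of $E$ with $X^J_l=V_l$ for all $l\notin J$.

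The following proposition contains Theorem~\ref{mthm:func}. Its remainder term will be used for the equality cases.

\begin{proposition}\label{prop:main}
Let $\psi_1,\dots,\psi_n$ be admissible potentials.
\begin{enumerate}
\item[(a)] Let $\Delta_J>0$ and $j\in J$. If all profiles are concave, then
\[
 \Pi_E(\Psi)-\mathcal D\ \ge\ \Delta_J\,\EE\Big[|w_j(X^J_j)|\prod_{l\in J\setminus\{j\}}d_l(X^J_l)\Big].
\]
If all profiles are convex, the same lower bound holds for $\mathcal D-\Pi_E(\Psi)$.
\item[(b)] If $E=\{x:\sum_ja_jx_j=0\}$ with $\sum_j|a_j|^2=1$, then
\[
 \Pi_E(\Psi)=\mathcal D+\sum_{j:\,a_j\ne0}|a_j|^2\,\EE\,w_j\Big(\frac1{a_j}\sum_{l\ne j}a_lV_l\Big).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $G_j$ and $F_j$ be the pullbacks under $L_j$ of the forms \eqref{eq:GF} belonging to $\psi_j$, and put $R_j=L_j^\sharp(\hat w_j\Omega)$. By independence, $G_1\cdots G_n=\EE\exp(i\langle t,S\rangle+\omega_M)$. Hence \eqref{eq:det}, \eqref{eq:wave} and Lemma~\ref{lem:area} give
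\[
 \lim_{\varepsilon\to0^+}\langle G_1\cdots G_n\rangle_\varepsilon=\Pi_E(\Psi).
\]
By Lemma~\ref{lem:reduction} and \eqref{eq:phi0}, we also have $\langle F_1\cdots F_n\rangle_\varepsilon\to\mathcal D$.

The forms $Z_j=F_1\cdots F_{j-1}G_{j+1}\cdots G_n$ are even, positive and closed by Lemma~\ref{lem:closed}. If $Y_j$ is the pullback of the form in Proposition~\ref{prop:planar}, then
\[
 Z_j(G_j-F_j)=Q(Z_jY_j)+Z_jR_j .
\]
The left-hand sides sum to $G_1\cdots G_n-F_1\cdots F_n$. By Lemma~\ref{lem:rules},
\begin{align}\label{eq:telescope}
 \Pi_E(\Psi)-\mathcal D=\lim_{\varepsilon\to0^+}\sum_{j=1}^n\langle Z_jR_j\rangle_\varepsilon .
\end{align}
If the profiles are concave, then each $R_j$ is positive and every summand is non-negative. If they are convex, then each $-R_j$ is positive and every summand is non-positive. This proves Theorem~\ref{mthm:func}.

For the remainder terms, let $\Delta_J>0$, and let $g_l$, $l\in J$, be bounded, continuous and integrable functions on $\CC$. The map $(v_l)_{l\in J}\mapsto\sum_{l\in J}L_l^*v_l$ has real Jacobian $\Delta_J$. By \eqref{eq:det}, the product $\prod_{l\in J}L_l^\sharp\Omega$ is therefore of top degree with coefficient $\Delta_J^2$. Since $P_WX^J=0$, we have $\sum_{l\notin J}L_l^*V_l=-\sum_{l\in J}L_l^*X^J_l$. Thus \eqref{eq:wave} yields
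\begin{align}\label{eq:top}
\begin{split}
 &\Big\langle\prod_{l\in J}L_l^\sharp(\hat g_l\Omega)\prod_{l\notin J}\EE e^{i\langle L_lt,V_l\rangle}\Big\rangle_\varepsilon\\
 &\qquad=\Delta_J^2\,\EE\int_{\CC^J}\gamma_\varepsilon\Big(\sum_{l\in J}L_l^*(v_l-X^J_l)\Big)\prod_{l\in J}g_l(v_l)\,dv
 \ \longrightarrow\ \Delta_J\,\EE\prod_{l\in J}g_l(X^J_l)
\end{split}
\end{align}
as $\varepsilon\to0^+$.

To prove (a), relabel the coordinates so that $j=n$, and keep only the last summand in \eqref{eq:telescope}. Split each factor of $Z_n=F_1\cdots F_{n-1}$ into the three positive forms in \eqref{eq:GF}. All resulting terms have the same sign. Keep the one that uses $\hat d_l\Omega$ for $l\in J\setminus\{n\}$ and the scalar part for $l\notin J$. Its limit is given by \eqref{eq:top}, and (a) follows.

In the situation of (b), we have $k=1$ and $\Delta_{\{j\}}=|a_j|^2$. If $a_j=0$, then $R_j=0$. Otherwise, $R_j$ is already of top degree, so only the scalar part of $Z_j$ contributes to \eqref{eq:telescope}. Now (b) follows from \eqref{eq:top} with $J=\{j\}$, since $w_j$ is even.
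\end{proof}

\section{Proof of Theorems~\ref{mthm:lq} and \ref{mthm:hyper}}

We now pass from admissible potentials to $\ell_q$-balls by smoothing $|z|^q$ at the origin. Fix $1\le q<\infty$. For $0\le\delta\le1$, let
\[
 \psi^\delta(z)=(\delta+|z|^2)^{q/2}+\log c_\delta,\qquad
 c_\delta=\int_\CC e^{-(\delta+|z|^2)^{q/2}}dz,
\]
and put $\Psi^\delta(x)=\sum_j\psi^\delta(x_j)$ and $c=c_0$. For $\delta>0$, the potential $\psi^\delta$ is admissible. Its profile is concave if $q\le2$ and convex if $q\ge2$.

The norm on $E$ with unit ball $P_EB_q^n$ is $x\mapsto\min_{\eta\in W}\|x+\eta\|_q$. For any norm on $\RR^{2m}$, the integral of $e^{-\|x\|^q}$ is $\Gamma(1+2m/q)$ times the volume of the unit ball. Applying this to both bodies in \eqref{eq:ratio} gives
\begin{align}\label{eq:rhoPi}
 \rho_q(E)=c^{k}\,\Pi_E(\Psi^0).
\end{align}

\begin{lemma}\label{lem:limit}
Proposition~\ref{prop:main} remains valid for $\psi_1=\dots=\psi_n=\psi^0$. In this case, $\mathcal D=(q/(2c))^k$, the variable $V_l$ has the law of $q\,\Gamma_l^{1-1/q}\theta_l$, and
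\begin{align}\label{eq:wq}
 w(v)=\frac1c\Big(1-\frac q2\Big)\,\EE\Big(1-\frac{|v|^2}{q^2\,\mathcal E^{2-2/q}}\Big)_+ .
\end{align}
\end{lemma}

\begin{proof}
The quantity $\kappa$ in \eqref{eq:hess} is given by the function
\[
 \kappa^\delta(z)=q(2-q)\,|z|^2(\delta+|z|^2)^{q/2-2}.
\]
Uniformly in $\delta\in[0,1]$ and $z\neq0$,
\[
 e^{-\psi^\delta(z)}\le c_1^{-1}e^{-|z|^q},\quad
 |\nabla\psi^\delta(z)|\le q(1+|z|)^{q-1},\quad
 |\kappa^\delta(z)|\le q|2-q|\,\frac{(1+|z|)^{q-1}}{|z|}.
\]
Let $\delta\to0$. By dominated convergence, $\Pi_E(\Psi^\delta)\to\Pi_E(\Psi^0)$ and $\Fi(\psi^\delta)\to\Fi(\psi^0)$. Since $1/|z|$ is locally integrable on $\CC$, the functions $w^\delta$ and $d^\delta$ from \eqref{eq:hdw} are uniformly bounded. Moreover, $w^\delta(v_\delta)\to w^0(v)$ and $d^\delta(v_\delta)\to d^0(v)$ whenever $v_\delta\to v$. Writing the expectations in Proposition~\ref{prop:main} as integrals against $e^{-\Psi^\delta}$, we see that they converge as well.

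In polar coordinates,
\[
 \Fi(\psi^0)=\frac{2\pi q^2}{c}\int_0^\infty r^{2q-1}e^{-r^q}dr=\frac{2\pi q}{c},
\]
which gives the value of $\mathcal D$. The law of $V_l$ follows from $|V_l|=q|\xi_l|^{q-1}$, as $|\xi_l|^q$ has the law of $\Gamma_l$. Finally,
\[
 w(v)=\frac{q(2-q)}{2c}\int_0^\infty\Big(1-\frac{|v|^2}{q^2r^{2q-2}}\Big)_+r^{q-1}e^{-r^q}dr,
\]
and the substitution $t=r^q$ gives \eqref{eq:wq}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:hyper}]
Insert the formulas of Lemma~\ref{lem:limit} into Proposition~\ref{prop:main}(b), multiply by $c$, and use \eqref{eq:rhoPi}. Indices with $a_j=0$ contribute zero to the claimed sum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:lq}]
Both inequalities follow from \eqref{eq:rhoPi}, Lemma~\ref{lem:limit} and Proposition~\ref{prop:main}(a). If $q\notin\{1,2\}$, then $|w|$ and $d$ are positive everywhere, so the inequalities are strict.

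To see that the constant is optimal, let $E_r=\{x\in\CC^r:x_1+\dots+x_r=0\}$. By Theorem~\ref{mthm:hyper},
\[
 \rho_q(E_r)=\frac q2+\Big(1-\frac q2\Big)\,
 \EE\bigg(1-\mathcal E^{2/q-2}\Big|\sum_{l=1}^{r-1}\Gamma_l^{1-1/q}\theta_l\Big|^2\bigg)_+ .
\]
By the central limit theorem, the modulus of the sum tends to infinity in probability. Hence $\rho_q(E_r)\to q/2$ as $r\to\infty$. The subspace $E_r\times\dots\times E_r\subseteq\CC^{kr}$, with $k$ factors, has codimension $k$, and its shadow integral factorizes. By \eqref{eq:rhoPi}, its ratio is $\rho_q(E_r)^k$, which tends to $(q/2)^k$.
\end{proof}

\section{Proof of Theorem~\ref{mthm:cross}}

The inequality in Theorem~\ref{mthm:cross} is trivial for $k=0$, and it is the case $q=1$ of Theorem~\ref{mthm:lq} otherwise. It remains to characterize equality.

For $q=1$, we have $c=2\pi$, the $V_l$ are uniform on the unit circle, and $w(v)=d(v)=\frac1{4\pi}(1-|v|^2)_+$. Thus, for $k\geq1$ and $\Delta_J>0$, Proposition~\ref{prop:main}(a) becomes
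\begin{align}\label{eq:remainder}
 \rho_1(E)\ge2^{-k}\Big(1+\Delta_J\,\EE\prod_{l\in J}\big(1-|X^J_l|^2\big)_+\Big).
\end{align}
Call two indices $j\ne l$ \emph{twins} if there is $\lambda\in\CC$ with $|\lambda|=1$ such that $x_l=\lambda x_j$ for all $x\in E$. The next lemma shows that, in the absence of twins, the remainder in \eqref{eq:remainder} is positive for some $J$.

\begin{lemma}\label{lem:vertex}
If $E$ has no twins, then there are $x\in E$ and an index set $I$ such that the coordinates in $I$ form a basis of the dual of $E$, and
\begin{align}\label{eq:vertex}
 |x_l|=1\quad\text{for }l\in I,\qquad |x_l|<1\quad\text{for }l\notin I .
\end{align}
\end{lemma}

\begin{proof}
Consider pairs $(I,x)$ satisfying \eqref{eq:vertex} such that the coordinates in $I$ are linearly independent on $E$. The pair $(\emptyset,0)$ is one of them. We show that $I$ can be enlarged whenever $|I|<m$.

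The set $\mathcal M=\{y\in E:|y_l|=1,\ l\in I\}$ is a product of $|I|$ circles and $m-|I|$ copies of $\CC$. A non-zero complex linear functional on $E$ cannot vanish on a non-empty open subset of $\mathcal M$. Its zero set is therefore nowhere dense in $\mathcal M$.

Choose $v\in E\setminus\{0\}$ with $v_l=0$ for $l\in I$. For $y\in\mathcal M$ and each $l$ with $v_l\ne0$, consider the disc
\[
 D_l(y)=\{z\in\CC:|y_l+zv_l|\le1\},
\]
which has center $-y_l/v_l$ and radius $1/|v_l|$. If two such indices $j\neq l$ satisfy $|v_j|=|v_l|$, then the functional $y_j/v_j-y_l/v_l$ is non-zero on $E$, since there are no twins. Hence we can choose $y\in\mathcal M$ near $x$, still satisfying \eqref{eq:vertex}, for which all these discs are distinct.

Their intersection is compact and contains $0$ in its interior, so its boundary is infinite. Distinct circles meet in at most two points. Thus some boundary point $z$ lies on exactly one circle $\partial D_j(y)$. The pair $(I\cup\{j\},y+zv)$ satisfies \eqref{eq:vertex}. Since $v_j\ne0$, the $j$-th coordinate is independent of those in $I$.
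\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:cross}]
We prove the equality statement by induction on $k$, the case $k=0$ being trivial. Let $k\ge1$.

Suppose first that $E$ has no twins. Take $(I,x)$ from Lemma~\ref{lem:vertex}, and let $J$ be the complement of $I$. Then $\Delta_J>0$, and $X^J$ lies in any given neighborhood of $x$ with positive probability. By \eqref{eq:remainder}, $\rho_1(E)>2^{-k}$. Such a subspace is also not of the form \eqref{eq:extremal}.

We may therefore assume that $x_n=\lambda x_{n-1}$ on $E$, where $|\lambda|=1$. Deleting the last coordinate defines an isomorphism $T$ of $E$ onto a subspace $E'\subseteq\CC^{n-1}$ of codimension $k-1$. Let $e_1,\dots,e_n$ be the standard basis of $\CC^n$. The vector $p=P_Ee_n$ is a unimodular multiple of $P_Ee_{n-1}$, and $P_E=T^*P_{E'}$ on $\CC^{n-1}$. Consequently,
\[
 P_EB_1^n=P_EB_1^{n-1}=T^*\big(P_{E'}B_1^{n-1}\big).
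\]
As $T^*T=\Id-pp^*$, it follows that
\begin{align}\label{eq:delete}
 \rho_1(E)=(1-|p|^2)\,\rho_1(E').
\end{align}
Now $|p|^2$ is the maximum of $|x_n|^2$ over the unit vectors of $E$, and $|x|^2\ge2|x_n|^2$ on $E$. Hence $|p|^2\le\frac12$, with equality if and only if $e_{n-1}+\lambda e_n\in E$, that is, $e_{n-1}\in E'$.

Since $\rho_1(E')\ge2^{-(k-1)}$, equation \eqref{eq:delete} shows that $\rho_1(E)=2^{-k}$ if and only if $\rho_1(E')=2^{-(k-1)}$ and $e_{n-1}\in E'$. By the induction hypothesis, this means that $E'$ is defined by $k-1$ relations as in \eqref{eq:extremal}, none of which involves the index $n-1$. Together with $x_n=\lambda x_{n-1}$, these relations put $E$ in the form \eqref{eq:extremal}. Conversely, if $E$ is of the form \eqref{eq:extremal}, we take the twins above to be one of its defining pairs. Then $E'$ has both properties, and $\rho_1(E)=2^{-k}$.
\end{proof}

\end{document}
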